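\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\D{\mathcal{D}}
\def\sZ{{}^*\mathbb{Z}}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title[Mean values for arbitrary polynomial systems]{On Vinogradov's mean value theorem for arbitrary polynomial systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a mean value estimate of Vinogradov type for every system of integer polynomials, in any number of variables and on any algebraic variety. No translation invariance is assumed, and the exponent is read off from osculating spaces. For an arbitrary finite set of integer points on an arbitrary algebraic surface, we show that up to the osculating exponent of the surface, and up to an arbitrarily small power of the height, the only obstruction to square root cancellation is concentration on a curve of small affine span.
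\end{abstract}

\maketitle

\section{Introduction}

Let $\Phi=(\Phi_1,\dots,\Phi_n)$ be polynomials in $d$ variables with integer coefficients. Let $X\subset\C^d$ be the zero set of finitely many further such polynomials; $X=\C^d$ is allowed. We study the sums
\begin{equation}\label{sum}
f(\alpha)=\sum_{x}a_x e^{2\pi i\,\alpha\cdot\Phi(x)},\qquad \alpha\in\T^n,
\end{equation}
where $x$ runs over $X\cap\Z^d\cap[-N,N]^d$. If all $a_x$ equal one, then $\|f\|_{2s}^{2s}$ is the number $J_s(N)$ of solutions, in this set, of
\begin{equation}\label{system}
\Phi(x_1)+\dots+\Phi(x_s)=\Phi(x_{s+1})+\dots+\Phi(x_{2s}).
\end{equation}

Put $V=\C^n$, and think of $u\in V$ as the polynomial $u\cdot\Phi$. Let $Y\subset X$ be an irreducible subvariety. For a smooth point $y\in Y$, let $V_y^j$ be the space of those $u$ for which $u\cdot(\Phi-\Phi(y))$, restricted to $Y$, vanishes at $y$ to order at least $j$. Let $V^\infty$ be the space of those $u$ for which $u\cdot\Phi$ is constant on $Y$. Given a subspace $W\subset V$, take $y$ general and define
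\[
\rk_Y W=\dim\frac{W}{W\cap V_y^2},\qquad \kappa_Y W=\sum_{j\ge1}\dim\frac{W\cap V^j_y}{W\cap V^\infty}.
\]
So $\rk_YW$ is the dimension of the image of $Y$ under the polynomials in $W$, and $\kappa_YW$ is the sum of their generic orders of vanishing. For $2\le r\le p<\infty$ put
\begin{equation}\label{gamma}
\Gamma_Y=\max_{W\subset V}\Big[\Big(1-\frac1r\Big)\dim Y-\frac{\rk_YW}{2}-\frac{\kappa_YV-\kappa_YW}{p}\Big],\qquad \Gamma=\max_{Y\subset X}\Gamma_Y .
\end{equation}
Points count as subvarieties, so $0\le\Gamma\le d$.

\begin{thm}\label{main-1}
Let $2\le r\le p<\infty$ and $N\ge2$. Suppose that $X$ is defined by at most $E$ polynomials, and that these and the $\Phi_i$ have degrees at most $E$ and coefficients at most $N^E$ in absolute value. Then for every $\epsilon>0$,
\begin{equation}\label{main-estimate}
\|f\|_{L^p(\T^n)}\lesssim N^{\Gamma+\epsilon}\|a\|_{\ell^r},
\end{equation}
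with a constant depending only on $d,n,E,p,r$ and $\epsilon$.
\end{thm}

In two variables the maximum is easy to evaluate.

\begin{cor}\label{two-variables}
Let $X=\C^2$, and suppose that $\Phi$ is non-constant on every curve. Let $\kappa=\kappa_XV$, and let $\rho$ be the largest dimension, modulo constants, of a subspace $W$ with $\rk_XW=1$. Then for every $s\ge1$,
\[
J_s(N)\lesssim_{\Phi,s,\epsilon} N^{\epsilon}\big(N^{2s}+N^{3s-\kappa+\rho(\rho+1)/2}+N^{4s-\kappa}\big).
\]
\end{cor}

If $1,\Phi_1,\dots,\Phi_n$ are linearly independent on a surface, then $\kappa$ is at least the sum of the first $n$ terms of the sequence $1,1,2,2,2,3,3,3,3,\dots$. Hence
\begin{equation}\label{kappa-lower}
\kappa\ge\Big(\frac{2\sqrt2}{3}-o(1)\Big)n^{3/2}.
\end{equation}
When $\rho(\rho+1)\le\kappa$ the middle term in Corollary \ref{two-variables} can be dropped. In that case \eqref{system} has $O(N^{2s+\epsilon})$ solutions for all $2s\le\kappa$, whatever the degrees of the $\Phi_i$ may be. For Prendiville's system \cite{Pre}, formed from the derivatives of a binary form of any degree, the corollary gives the sharp bound; see Subsection \ref{sub-binary}. The cubic case, where $\kappa=9$, is the theorem of Guo \cite{Guo}.

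The exponent $\Gamma$ takes every complex subvariety into account, whether or not the coefficients $a_x$ are concentrated on it. For surfaces we can do better. Take $d=n$ and $\Phi(x)=x$, and write $\kappa(Y)=\kappa_YV$. A curve whose affine span has dimension $m$ has $\kappa=m(m+1)/2$. For a finite set $A\subset\Z^n$, let $\Lambda_p(A)$ be the best constant in $\|f\|_p\le\Lambda_p(A)\|a\|_2$ for coefficients supported on $A$.

\begin{thm}\label{main-2}
Let $X\subset\C^n$ be an irreducible algebraic surface, and let $2\le p\le\kappa(X)$. For every $N\ge2$ and every set $A\subset X\cap\Z^n\cap[-N,N]^n$,
\[
\Lambda_p(A)\lesssim_{X,p,\epsilon}N^\epsilon\Big(1+\max_{C}|A\cap C|^{\frac12-\frac{\kappa(C)}{p}}\Big),
\]
where $C$ runs over the irreducible curves in $X$ with $2\kappa(C)<p$.
\end{thm}

Suppose, for example, that $X$ spans $\C^9$, so that $\kappa(X)\ge20$. If $A$ has boundedly many points on each curve of $X$ that lies in a three dimensional affine space, then $x_1+\dots+x_{10}=x_{11}+\dots+x_{20}$ has $O(N^\epsilon|A|^{10})$ solutions in $A$. In general, square root cancellation holds for about $n^{3/2}$ moments, by \eqref{kappa-lower}. The following case, which concerns the surface studied in \cite{Guo}, shows that the range $p\le\kappa(X)$ cannot be enlarged in general.

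\begin{cor}\label{cubic}
Let $\Psi(t,s)$ be an integer binary cubic form, irreducible over $\Q$, and let $\Phi=(t,s,\Psi_t,\Psi_s,\Psi)$. Then the sum \eqref{sum} over $\Z^2\cap[-N,N]^2$ satisfies $\|f\|_9\lesssim_{\Psi,\epsilon}N^\epsilon\|a\|_2$. This fails for every exponent greater than $9$.
\end{cor}

The corresponding Euclidean $\ell^2L^9$ decoupling into squares is false, since a real root of $\Psi$ produces a parabola in the surface.

Let us compare these results with earlier work. Vinogradov's system was treated by Bourgain, Demeter and Guth \cite{BDG} and by Wooley \cite{Woo}. The latter paper allows arbitrary polynomials in one variable with non-zero Wronskian, which is the case $d=1$ of Theorem \ref{main-1} apart from the uniformity in the coefficients. In several variables, Parsell, Prendiville and Wooley \cite{PPW} handled all translation-dilation invariant systems for large $s$. Bounds for all $s$ have been obtained for particular invariant families: see \cite{BD,BDGuo,GZ} for Parsell--Vinogradov systems, \cite{GZK} for Arkhipov--Chubarikov--Karatsuba systems, and \cite{GOZZK} for quadratic forms, where the exponent is a maximum similar to \eqref{gamma}. Wooley \cite{Woo2} has recently treated the two-variable systems $\varphi_j(u),v\varphi_j'(u)$. The results closest to Theorem \ref{main-2} concern the fourth moment. For surfaces in $\mathbb R^3$ they are due to Guth, Maldague and Oh \cite{GMO} and to Jing and Wu \cite{JW}, and Hu \cite{Hu} considers more general varieties. The bound in \cite{JW} has no dependence on the height, and ours does not imply it. We also do not claim that $\Gamma$ is optimal for each individual system, and we do not have an analogue of Theorem \ref{main-2} in higher dimensions.

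Finally we describe what is new in the proof. A decoupling argument ordinarily rescales small pieces of the variety. These converge to an osculating model, which may contain lines even when $X$ does not. We never rescale. Instead we decouple to a bounded depth at one prime and then pass to another prime, at which a residue class is again just a subset of $X$. Only actual subvarieties of $X$ appear in this way. The estimate at one prime comes from a short entropy argument (Lemma \ref{multilinear}). It uses a single Brascamp--Lieb datum, containing the osculating spaces of all orders, and needs no induction on the degree. For Theorem \ref{main-2} we add the observation that curves modulo a prime either carry few residue classes or are almost disjoint.

Several ingredients are borrowed. The passage from multilinear to linear estimates is that of Bourgain and Guth \cite{BG}, with lower dimensional varieties treated in the spirit of \cite{Oh,GZ}. The relation between Brascamp--Lieb inequalities, subspace conditions and entropy comes from \cite{BCCT,CC}. Cutting an anisotropic box into scales by submodularity appears in \cite{BH}, and the choice of a prime of good reduction appears in the determinant method \cite{HB}. For decoupling over $\Q_q$ see \cite{GLY}. Entropy is used in a different way in \cite{LX,OR}. No earlier decoupling theorem is assumed.

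\medskip
{\bf Notation:} We say that $f$ is supported on $A$ if its coefficients are. For a set $\theta\subset\Z^d$, $f_\theta$ is the part of \eqref{sum} with $x\in\theta$. Put
\[
\D_m(f)=\Big(\sum_{\theta \bmod m}\|f_\theta\|_p^r\Big)^{1/r},\qquad B_m=m^{-1}\Z^n/\Z^n\subset\T^n,
\]
where $\theta$ runs over the residue classes of $\Z^d$ modulo $m$. For such $\theta$, the function $|f_\theta|$ is constant on the cosets of $B_m$. We often prove a bound by a sum $\sum_t c_t\D_{m_t}$ with all norms taken over a finite subgroup of $\T^n$. A translation in $\alpha$ only changes the coefficients, so the bound then holds on every coset. By Minkowski's inequality and $r\le p$, it also holds on every union of cosets, including $\T^n$. We use this without comment.

\section{Brascamp--Lieb inequalities and multilinear decoupling}

In this section $Q\ge2$ is an integer, logarithms and entropies are to base $Q$, and $G=(\Z/Q\Z)^n$. For a finite group $U$ write $\ell(U)=\log|U|$. A function $g$ on subgroups is submodular if $g(U\cap U')+g(U+U')\le g(U)+g(U')$. The first lemma is a form of the Harder--Narasimhan filtration.

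\begin{lem}\label{BL}
Let $g$ be a submodular function on the subgroups of $G$, with $g(0)=0$ and $0\le g(U')-g(U)\le\ell(U'/U)$ whenever $U\subset U'$. Then there is a random subgroup $S$ such that $g(U)\ge\E\,\ell((U+S)/S)$ for every $U$, with equality for $U=G$.
\end{lem}

\begin{proof}
Start from $S_0=0$. While $S_{a-1}\ne G$, choose $S_a\supsetneq S_{a-1}$ to minimise the slope
\[
\gamma_a=\frac{g(S_a)-g(S_{a-1})}{\ell(S_a/S_{a-1})}.
\]
This ends with $S_m=G$, and minimality gives $0\le\gamma_1\le\dots\le\gamma_m\le1$. By submodularity and minimality,
\[
g(U\cap S_a)-g(U\cap S_{a-1})\ge g\big((U\cap S_a)+S_{a-1}\big)-g(S_{a-1})\ge\gamma_a\,\ell\Big(\frac{U\cap S_a}{U\cap S_{a-1}}\Big),
\]
with equality for $U=G$. Put $\gamma_0=0$ and $\gamma_{m+1}=1$, let $S=S_a$ with probability $\gamma_{a+1}-\gamma_a$, and sum by parts.
\end{proof}

\begin{lem}\label{multilinear}
Given $n,p,r$, an integer $k\ge2$ and $\epsilon,L>0$, there is an integer $T$ with the following property. For $1\le i\le M$, let $A_i\subset\Z^d$ be a finite set contained in one class modulo $Q^2$, and let $U_i^1=G,U_i^2,\dots,U_i^k$ be subgroups of $G$. Let $\sigma_1,\sigma_2,\gamma\in[-L,L]$. Assume the following, where $2\le t\le T$ and $\theta$ is any class modulo $Q^t$.
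\begin{enumerate}
\item[(i)] Each element of $U_i^j$ has a lift $u\in\Z^n$ such that $u\cdot\Phi$ is constant modulo $Q^{jt-1}$ on $A_i\cap\theta$. The lift may depend on $\theta$.
\item[(ii)] The set $A_i$ meets at most $Q^{\sigma_1t}$ classes modulo $Q^t$. The points of $A_i\cap\theta$ with a given value of $\Phi$ modulo $Q^{t+1}$ lie in at most $Q^{\sigma_2}$ classes modulo $Q^{t+1}$.
\item[(iii)] For every subgroup $S\subset G$,
\[
\frac1M\sum_{i=1}^M\Big[\frac12\,\ell\Big(\frac{G}{U_i^2+S}\Big)-\frac1p\sum_{j=1}^k\ell\Big(\frac{U_i^j+S}{S}\Big)\Big]\le\gamma .
\]
\end{enumerate}
Put $\Gamma'=(\frac12-\frac1r)\sigma_1+\frac12\sigma_2+\gamma$. Then for $f_i$ supported on $A_i$, and with norms taken over $B_{Q^T}$,
\[
\big\|\min_i|f_i|\big\|_p\le Q^{-L}\sum_{t=2}^{T}Q^{(\Gamma'+\epsilon)t}\sum_{i=1}^M\D_{Q^t}(f_i).
\]
\end{lem}

\begin{proof}
Use counting measure, and assume that the left side is not zero. Let $\alpha$ be a random point of $B_{Q^T}$, with law proportional to $\min_i|f_i|^p$. For a subgroup $\Pi$, put $h(\Pi)=H(\alpha+\Pi)+\ell(\Pi)$, where $H(\alpha+\Pi)$ is the entropy of the coset containing $\alpha$. Then $h$ is submodular, and for $\Pi\subset\Pi'$,
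\begin{equation}\label{increment}
h(\Pi')-h(\Pi)=\ell(\Pi'/\Pi)-H(\alpha+\Pi\mid\alpha+\Pi')\in[0,\ell(\Pi'/\Pi)].
\end{equation}
If $F\ge0$ is $\Pi$-invariant and $F'$ is its average over $\Pi'$, then
\begin{equation}\label{gibbs}
\log\sum F\ge\E\log F(\alpha)+h(\Pi),\qquad \E\log\frac{F(\alpha)}{F'(\alpha)}\le h(\Pi')-h(\Pi).
\end{equation}
The first inequality is Jensen's. The second is the first, applied on each coset of $\Pi'$.

For $0\le s<T$ and a subgroup $U\subset G$, define
\[
g_s(U)=h(B_{Q^s}+Q^{-s-1}U)-h(B_{Q^s}),\qquad g_s^j=\frac1M\sum_ig_s(U_i^j).
\]
Lemma \ref{BL} applies to $g_s$. Together with (iii), it gives
\begin{equation}\label{BL-scale}
\frac12(g_s^1-g_s^2)-\frac1p\sum_{j=1}^kg_s^j\le\gamma .
\end{equation}

\emph{Orthogonality.} Let $F_{i,s}=\sum_{\theta\bmod Q^s}|f_{i,\theta}|^2$. Since $F_{i,2}=|f_i|^2$, for each $i$ we have
\begin{equation}\label{top}
\log\big\|\min_{i'}|f_{i'}|\big\|_p=\E\log\min_{i'}|f_{i'}(\alpha)|+\frac{H(\alpha)}p\le\frac12\E\log F_{i,2}(\alpha)+\frac{H(\alpha)}p .
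\end{equation}
Let $2\le s<T$. As $2s-1\ge s+1$, hypothesis (i) shows that $F_{i,s}$ is invariant under $B_{Q^s}+Q^{-s-1}U_i^2$. By orthogonality and (ii), its average over $B_{Q^{s+1}}$ is at most $Q^{\sigma_2}F_{i,s+1}$. Hence \eqref{gibbs} gives
\begin{equation}\label{bessel}
\E\log F_{i,s}(\alpha)\le\E\log F_{i,s+1}(\alpha)+\sigma_2+g_s(G)-g_s(U_i^2).
\end{equation}

\emph{Local constancy.} Fix $i$ and $2\le t\le T/k$. Given $\alpha$, choose a class $\theta$ modulo $Q^t$ with probability $|f_{i,\theta}(\alpha)|^2/F_{i,t}(\alpha)$. Let $h_\theta$ be defined like $h$, from the law of $\alpha$ conditioned on $\theta$. Let $\Pi_\theta$ be the group of those $\beta\in B_{Q^T}$ for which $\beta\cdot\Phi$ is constant modulo one on $A_i\cap\theta$. Then $|f_{i,\theta}|$ is $\Pi_\theta$-invariant.

Suppose that $(j-1)t\le s\le jt-2$. By (i), the group $(\Pi_\theta\cap B_{Q^{s+1}})+B_{Q^s}$ contains $B_{Q^s}+Q^{-s-1}U_i^j$. So submodularity gives
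\[
h_\theta(\Pi_\theta\cap B_{Q^{s+1}})-h_\theta(\Pi_\theta\cap B_{Q^s})\ge h_\theta(B_{Q^s}+Q^{-s-1}U_i^j)-h_\theta(B_{Q^s}).
\]
The groups on the right do not depend on $\theta$. Conditioning does not increase entropy, so by \eqref{increment} the mean of the right side is at least $g_s(U_i^j)$. Summing over $s$,
\[
\E\,h_\theta(\Pi_\theta)\ge H(\alpha\mid\theta)+\Sigma_{i,t},\qquad \Sigma_{i,t}=\sum_{j=1}^k\ \sum_{s=(j-1)t}^{jt-2}g_s(U_i^j).
\]
By Jensen's inequality and \eqref{gibbs},
\[
\log\D_{Q^t}(f_i)\ge\E\log|f_{i,\theta}(\alpha)|+\frac1p\E\,h_\theta(\Pi_\theta)+\frac1rH(\theta).
\]
The first term equals $\frac12\E\log F_{i,t}(\alpha)-\frac12H(\theta\mid\alpha)$. If $I\ge0$ is the mutual information of $\alpha$ and $\theta$, then $H(\alpha\mid\theta)=H(\alpha)-I$ and $H(\theta)=H(\theta\mid\alpha)+I$. Using $2\le r\le p$ and $H(\theta\mid\alpha)\le\sigma_1t$, we obtain
\begin{equation}\label{bottom}
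\log\D_{Q^t}(f_i)\ge\frac12\E\log F_{i,t}(\alpha)+\frac{H(\alpha)+\Sigma_{i,t}}{p}-\Big(\frac12-\frac1r\Big)\sigma_1t .
\end{equation}

\emph{Averaging over scales.} Let $\Xi_t=\log\|\min_i|f_i|\|_p-\frac1M\sum_i\log\D_{Q^t}(f_i)$. From \eqref{top}, \eqref{bessel} and \eqref{bottom},
\[
\Xi_t\le(\Gamma'-\gamma)t+\frac12\sum_{1\le s<t}(g_s^1-g_s^2)-\frac1p\sum_{j=1}^k\ \sum_{\substack{(j-1)t\le s<jt\\ s\ge1}}g_s^j+O(1).
\]
Here and below the constants depend only on $n,k,L$. Multiply by $t^{-2}$ and sum over $2\le t\le T/k$. For $1\le j\le k$ and $1\le s<T$,
\[
\sum_{\substack{2\le t\le T/k\\ (j-1)t\le s<jt}}\frac1{t^2}=\frac1s+O\Big(\frac1{s^2}+\frac1T\Big).
\]
The main term is the same for every $j$. Since $0\le g_s^j\le n$, the errors contribute $O(1)$ in total, and \eqref{BL-scale} yields
\[
\sum_{2\le t\le T/k}\frac{\Xi_t-\Gamma't}{t^2}\le O(1).
\]
The harmonic series diverges. So if $T$ is large enough, then $\Xi_t\le(\Gamma'+\epsilon)t-L$ for some $t$.
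\end{proof}

\section{Transversality on a variety}\label{section-transversality}

\subsection{Generic primes}

We need estimates that are uniform in the prime and in families of subvarieties. An ultrapower with respect to a non-principal ultrafilter on $\mathbb N$ provides this uniformity. Besides the transfer principle, we use two familiar facts. A decreasing sequence of non-empty internal sets has non-empty intersection (saturation). An internal subset of ${}^*\mathbb N$ containing all unlimited numbers contains a standard number (underspill).

Let $\Phi$ and the equations of $X$ be finitely many polynomials of standard degree with coefficients in $\sZ$. The numbers $d,n,p,r,\epsilon$ are standard. So is $\Gamma$, because \eqref{gamma} allows only finitely many values in $[0,d]$. Call an unlimited prime $q$ \emph{generic} if it divides no non-zero element of the ring generated by the coefficients. In this section and the next we fix a generic prime $q$, and put
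\[
O=\sZ\Big/\bigcap_{m\in\mathbb N}q^m\,\sZ .
\]
By saturation, $O$ is a complete discrete valuation ring with uniformiser $q$. Its residue field has characteristic zero. Let $K$ be its field of fractions and $v$ its valuation. We say that $x\in\sZ^d$ \emph{lies on} a closed set $Y\subset\mathbb A^d_K$ if its image in $O^d$ does. Polynomials over $O$ will be lifted to $\sZ$ when convenient.

If $Y\subset X_K$ is geometrically irreducible, define $\Gamma_Y$ by \eqref{gamma}, using subspaces of $K^n$. Then
\begin{equation}\label{lefschetz}
\Gamma_Y\le\Gamma .
\end{equation}
Indeed, since $q$ is generic, the field generated by the coefficients embeds in $K$. A pair $(Y,W)$ is defined over a finitely generated extension of this field, and the extension embeds over it in ${}^*\C$. At fixed degree, irreducibility, dimension and generic ranks of jets are first order conditions on the coefficients. Hence $(Y,W)$ gives an internal pair with the same invariants. If $Y$ is irreducible over $K$ but not geometrically irreducible, put $\Gamma_Y=0$.

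\subsection{The multilinear estimate on a variety}

Suppose that we are given polynomials $\Delta,\psi_1,\dots,\psi_D$ over $\sZ$. A \emph{test polynomial} is a sum $\sum c_m\psi_m$ with $c_m\in\sZ$ not all divisible by $q$. Points $x_1,\dots,x_M$ are \emph{$\lambda$-transverse} if $q^\lambda\nmid\Delta(x_i)$ for every $i$, and every test polynomial is divisible by $q^\lambda$ at fewer than $D$ of them. This depends only on the points modulo $q^\lambda$.

\begin{prop}\label{transverse}
Let $Y\subset X_K$ be closed and irreducible, of dimension $\delta\ge1$. There are a polynomial $\Delta$ not vanishing identically on $Y$, polynomials $\psi_1,\dots,\psi_D$ linearly independent on $Y$, and a standard integer $M$, with the following property. For all standard $\lambda,L\ge1$ there is a standard $T$ such that, with norms over $B_{q^T}$,
\[
\big\|\min_{i\le M}|f_i|\big\|_p\le q^{-L}\sum_{t=\lambda}^Tq^{(\Gamma_Y+\epsilon)t}\sum_{i=1}^M\D_{q^t}(f_i)
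\]
whenever $x_1,\dots,x_M$ are $\lambda$-transverse and each $f_i$ is an internal sum supported on points that lie on $Y$ and are congruent to $x_i$ modulo $q^\lambda$.
\end{prop}

\begin{proof}
If $Y$ is not geometrically irreducible, it has no smooth $K$-point. The statement is then trivial once $\Delta$ vanishes on the singular locus. So assume that $Y$ is geometrically irreducible.

Keep a maximal set of the $\Phi_i$ that is linearly independent on $Y$ modulo constants, and freeze the coordinates of $\alpha$ belonging to the others. This does not change $\kappa_YV$ or $\delta':=\rk_YV$. So we may assume that $V^\infty=0$.

\emph{Choice of the data.} We may assume that the first $\delta$ coordinates form a transcendence basis of $K(Y)$. Let $\partial^\beta$ denote derivatives with respect to them, and put
\[
V^j=\{u\in K(Y)^n:\ u\cdot\partial^\beta\Phi=0\text{ for }1\le|\beta|<j\}.
\]
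Choose $k\ge2$ with $V^{k+1}=0$. Let $R_j$ be a matrix over $O[x]$ whose columns form a basis of $V^j$, with $R_1$ the identity. Each of the last $d-\delta$ coordinates satisfies a minimal equation over the first $\delta$, with coefficients in $O$. Let $\Delta$ be the product of the derivatives of these equations in their last variables, multiplied by a numerator of a non-zero $\delta'\times\delta'$ minor of the matrix of first derivatives of $\Phi$ on $Y$.

Let $E_0$ bound the degree of any product of maximal minors, one from each $R_j$. The polynomials over $O$ of degree at most $E_0$, restricted to $Y$, form a free $O$-module. Let $\psi_1,\dots,\psi_D$ be a basis. We choose $M$ so that $D/M$ is sufficiently small in terms of $d,n,k,\epsilon$.

Given $\lambda$, we write $C$ for standard constants depending on $\lambda$ and the data above. Put $Q=q^b$, with $b$ standard and large in terms of these constants. Splitting each $f_i$ into classes modulo $Q^2$ costs a standard power of $q$, which the parameter $L$ in Lemma \ref{multilinear} absorbs. So we may assume that the support $A_i$ of $f_i$ lies in one class modulo $Q^2$, and that $x_i\in A_i$. Let $U_i^j\subset(\sZ/Q)^n$ be generated by the columns of $R_j(x_i)$. We check the hypotheses of Lemma \ref{multilinear}, which applies by transfer.

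\emph{Hypotheses {\rm(i)} and {\rm(ii)}.} Let $x,x'\in A_i$, and let $z$ consist of the first $\delta$ coordinates of $x'-x$. Since $v(\Delta(x))<\lambda$, Hensel's lemma expresses $x'-x$ as a power series in $z$ whose coefficients of degree $j$ have valuation at least $-Cj$. Likewise, in $K$,
\begin{equation}\label{taylor}
\Phi(x')=\sum_\beta\frac{\partial^\beta\Phi(x)}{\beta!}z^\beta,\qquad v(\partial^\beta\Phi(x))\ge-C|\beta|.
\end{equation}
The columns of $R_j(x)$ are congruent modulo $Q$ to those of $R_j(x_i)$, and they annihilate the terms of \eqref{taylor} with $1\le|\beta|<j$. If $x'\equiv x\pmod{Q^t}$, the terms with $|\beta|\ge j$ have valuation at least $j(bt-C)\ge b(jt-1)$. This proves (i).

The class of $x'$ modulo $Q^t$ is determined by $z$ modulo $q^CQ^t$. So we may take $\sigma_1=\delta+C/b$. Suppose next that $t\ge2$, $x'\equiv x\pmod{Q^t}$ and $\Phi(x')\equiv\Phi(x)\pmod{Q^{t+1}}$. Then the linear term of \eqref{taylor} vanishes modulo $Q^{t+1}$. Its matrix has a $\delta'\times\delta'$ minor of valuation at most $C$. This leaves at most $q^CQ^{\delta-\delta'}$ possibilities for $x'$ modulo $Q^{t+1}$. So we may take $\sigma_2=\delta-\delta'+C/b$.

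\emph{Hypothesis {\rm(iii)}.} Put $\gamma_0=\Gamma_Y-(1-\frac1r)\delta+\frac12\delta'$. Call a tuple of sets $I_j\subset\{1,\dots,n\}$ with $|I_j|=\dim V^j$ \emph{admissible} if
\begin{equation}\label{admissible}
\frac12\big(n-m-|I_2\cap(m,n]|\big)-\frac1p\sum_{j=1}^k|I_j\cap(m,n]|\le\gamma_0\qquad(0\le m\le n).
\end{equation}
For $w\in GL_n(\sZ)$, let $P_{w,I}$ be the product over $j$ of the minors of $wR_j$ with rows $I_j$.

For each $w$ there is an admissible $I$ with $P_{w,I}\ne0$ on $Y$. To see this, put $m$ in $I_j$ when row $m$ of $wR_j$ is not in the span, over $K(Y)$, of the later rows. Let $W_m\subset K^n$ be the space on which the last $n-m$ coordinates of $wu$ vanish. Then $|I_j\cap(m,n]|=\dim(V^j+W_m)/W_m$. The left side of \eqref{admissible} is therefore
\[
\frac12(\delta'-\rk_YW_m)-\frac1p(\kappa_YV-\kappa_YW_m),
\]
and this is at most $\gamma_0$ by \eqref{gamma}.

The coordinates of $P_{w,I}$ in the basis $\psi_1,\dots,\psi_D$ are polynomials in $w$ over $O$. For standard $c$, consider the set of $w$ for which all these coordinates, for all admissible $I$, are divisible by $q^c$. These sets are internal and decreasing, and their intersection is empty. By saturation one of them is empty. Thus for every $w$, some admissible $P_{w,I}$ equals on $Y$ a test polynomial times $q^c$, with $c\le C$. By transversality, the minors that make up this $P_{w,I}$ have valuation at most $C$ at all but $D$ of the $x_i$.

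Now let $S$ be an internal subgroup. By the Smith normal form there are $w$ and $0\le a_1\le\dots\le a_n\le b$ such that $S$ is defined by the congruences $(wu)_m\equiv0\pmod{q^{a_m}}$. Choose $I$ for this $w$. Projecting to the coordinates in $I_j$, we find for all but $D$ indices $i$ that
\[
b\,\ell\Big(\frac{U_i^j+S}{S}\Big)\ge\sum_{m\in I_j}a_m-C=\sum_{c=0}^{b-1}|I_j\cap(m_c,n]|-C,
\]
where $m_c=|\{m:a_m\le c\}|$. Also $b\,\ell(G/S)=\sum_{c=0}^{b-1}(n-m_c)$. Summing \eqref{admissible} over $m=m_c$, and bounding the remaining indices trivially, we get (iii) with $\gamma=\gamma_0+C/b+O_{d,n,k}(D/M)$.

With these values, $\Gamma'\le\Gamma_Y+\epsilon/2$ once $M$ and then $b$ are large. Lemma \ref{multilinear}, with $\epsilon/2$ in place of $\epsilon$, completes the proof.
\end{proof}

We may always replace $\Delta$ by a multiple that does not vanish identically on $Y$. If $\Phi$ is standard and $Y$ is defined over $\Q$, then, since $\Q\subset O$, we can choose $\Delta,\psi_1,\dots,\psi_D\in\Z[x]$ and $M$ independently of $q$.

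\section{From multilinear to linear decoupling}

Let $A\subset\sZ^d$ be an internal finite set lying on a closed set $Y\subset X_K$ of dimension $\delta\ge1$. Let $Y_1,\dots,Y_l$ be the components of $Y$ of dimension $\delta$. For each $Y_a$, take the data $\Delta_a,D_a,M_a$ and the test polynomials of Proposition \ref{transverse}, with $\Delta_a$ vanishing on all the other components of $Y$. Call a tuple $P=(P_1,\dots,P_l)$ \emph{exceptional} if each $P_a$ is the product of $\Delta_a$ and at most $2^{M_a}$ test polynomials of $Y_a$. Put
\[
Z(P,\mu)=\{x:\ q^\mu\mid P_a(x)\text{ for all }a\}.
\]

\begin{lem}\label{dichotomy}
Let $\mu,L,L'$ be standard positive integers, and put $\lambda=\mu\max_aD_a$. There is a standard $T\ge\lambda$ with the following property. For each $f$ supported on $A$, the cosets of $B_{q^\lambda}$ in $B_{q^T}$ can be divided internally into broad and narrow ones, so that the following hold.
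\begin{enumerate}
\item[(a)] The $L^p$ norm of $f$ on the union of the broad cosets is at most
\[
q^{-L}\sum_{t=1}^Tq^{(\max_a\Gamma_{Y_a}+\epsilon)t}\,\D_{q^t}(f).
\]
\item[(b)] On each narrow coset there is an exceptional $P$ such that, with $\omega$ running over the classes modulo $q^\lambda$,
\[
\sum_{\omega\not\subset Z(P,\mu)}|f_\omega|\le q^{-L'}\max_\omega|f_\omega| .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Fix a coset. Call $\omega$ significant if $|f_\omega|>q^{-L'-d\lambda}\max_{\omega'}|f_{\omega'}|$ there. For each $a$ we try to select points $x_1,\dots,x_{M_a}$ of $A$ from significant classes, one at a time. For every set $J$ of fewer than $D_a$ points already selected, including the empty set, fix a test polynomial $P_J$ vanishing on $J$. The next point $x$ is required to satisfy $q^\mu\nmid\Delta_a(x)\prod_JP_J(x)$. If the selection stops early for every $a$, then (b) holds, and we call the coset narrow.

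Otherwise the selection is completed for some $a$, and we call the coset broad. We claim that the selected points are $\lambda$-transverse. Take $D_a$ of them, say $y_1,\dots,y_{D_a}$ in the order of selection. The matrix $(P_{\{y_1,\dots,y_{i-1}\}}(y_j))_{i,j}$ is triangular, and its determinant has valuation less than $\lambda$. This determinant is a multiple of $\det(\psi_i(y_j))$. By Cramer's rule, no test polynomial is divisible by $q^\lambda$ at all the $y_j$. This proves the claim.

Let $\omega_i$ be the class of $x_i$. The polynomial $\Delta_a$ does not vanish in $O$ at any point of $A\cap\omega_i$, so these points lie on $Y_a$. On our coset, $|f|\le q^{L'+2d\lambda}\min_i|f_{\omega_i}|$. The number of tuples $(\omega_i)$ is at most a standard power of $q$. Summing Proposition \ref{transverse} over them, with a larger value of $L$, gives (a).
\end{proof}

\begin{prop}\label{linear}
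Let $A$ be an internal finite set lying on a closed set $Y\subset X_K$. For every standard $L$ there is a standard $T$ such that all $f$ supported on $A$ satisfy, with norms over $B_{q^T}$,
\begin{equation}\label{one-prime}
\|f\|_p\le q^{-L}\sum_{t=1}^Tq^{(\Gamma+\epsilon)t}\,\D_{q^t}(f).
\end{equation}
\end{prop}

\begin{proof}
Note that \eqref{one-prime} for one value of $T$ implies it for all larger values, standard or not. We use induction on $\dim Y$. If $Y$ is finite, then for standard $t$ the set $A$ meets a bounded number of classes modulo $q^t$. It suffices to take $\epsilon t\ge L+1$ and use the triangle inequality.

Let $\dim Y\ge1$. If $\mu$ is unlimited and $P$ is exceptional, then $A\cap Z(P,\mu)$ lies on $Y\cap\{P_1=\dots=P_l=0\}$, which has smaller dimension. So the following internal statement about $\mu$ holds for all unlimited $\mu$: for every exceptional $P$ and every sum supported on $A\cap Z(P,\mu)$, inequality \eqref{one-prime} holds with $(\mu,L+1)$ in place of $(T,L)$. By underspill, it holds for a standard $\mu\ge1$.

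Apply Lemma \ref{dichotomy} with this $\mu$, with $L+1$, and with a large $L'$. On a narrow coset, write $Z=Z(P,\mu)$. By (b), both $\|f-f_Z\|_p$ and the numbers $\D_{q^t}(f-f_Z)$, $t\le\mu$, are at most $q^{-L'}\D_{q^\lambda}(f)$ there. Applying the choice of $\mu$ to $f_Z$, we get on this coset
\[
\|f\|_p\le q^{-L-1}\sum_{t=1}^{\mu}q^{(\Gamma+\epsilon)t}\,\D_{q^t}(f)+q^{-L-1}\D_{q^\lambda}(f).
\]
Sum over the narrow cosets, and add (a), using \eqref{lefschetz}. Since $q\ge3$, this gives \eqref{one-prime}.
\end{proof}

\section{Iteration}

\subsection{Proof of Theorem \ref{main-1}}

Suppose that \eqref{main-estimate} fails with $2\epsilon$ in place of $\epsilon$. Take an ultraproduct of counterexamples whose constants tend to infinity. The trivial bound shows that $N$ is unlimited.

The ring generated by the coefficients is countable. Each of its non-zero elements is at most a standard power of $N$ in absolute value, so it has $O(\log N)$ prime factors. By saturation there is an internal set $\mathcal Q$ of at least $(\log N)^2$ generic primes between $(\log N)^3$ and $2(\log N)^3$. Let $A=X\cap\sZ^d\cap[-N,N]^d$. By Proposition \ref{linear} and underspill, there is one standard $T$ such that \eqref{one-prime} holds with $L=1$ for every $q\in\mathcal Q$. We use it with norms over the torus.

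Let $\mathcal R(m)$ be the best constant in $\|f\|_p\le\mathcal R(m)\|a\|_r$ for sums supported on the intersection of $A$ with a single class modulo $m$. Put $N_1=2N(2(\log N)^3)^T$. We claim that
\[
\mathcal R(m)\le(N_1/m)^{\Gamma+\epsilon}\qquad(1\le m\le N_1).
\]
If $m>2N$, a class contains at most one point of $A$, so $\mathcal R(m)\le1$. If $m\le2N$, choose $q\in\mathcal Q$ not dividing $m$. By \eqref{one-prime}, the Chinese remainder theorem and downward induction,
\[
\mathcal R(m)\le\frac1q\sum_{t=1}^Tq^{(\Gamma+\epsilon)t}\,\mathcal R(mq^t)\le\frac Tq\Big(\frac{N_1}m\Big)^{\Gamma+\epsilon}.
\]
This proves the claim. In particular $\mathcal R(1)\le N^{\Gamma+2\epsilon}$, a contradiction. \qed

\subsection{Systems in two variables}\label{sub-binary}

To prove Corollary \ref{two-variables}, take $r=p=2s$ and $a_x=1$. Then $J_s(N)\lesssim N^{2s\Gamma+2+\epsilon}$. For $Y=\C^2$, a subspace $W$ contributes
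\[
4s-s\rk_YW-\kappa+\kappa_YW
\]
to $2s\Gamma+2$. According as the rank is $2$, $1$ or $0$, this is at most $2s$, $3s-\kappa+\rho(\rho+1)/2$ or $4s-\kappa$. A curve $Y$ contributes $2s+1-s\rk_YW-(\kappa_YV-\kappa_YW)$. This is at most $2s$, because $\kappa_YV\ge1$. A point contributes $2$. The corollary follows.

Now let $\Psi$ be an integer binary form of degree $k\ge2$ that is not a multiple of a power of a linear form. Let $\Phi$ be a basis of the span of its partial derivatives of positive degree, chosen from among those derivatives and including $\Psi$. The system is homogeneous and translation invariant, so $\kappa$ is the sum of the degrees of the $\Phi_i$. There are at least two of them in each degree from $1$ to $k-1$, since a catalecticant of rank one would make $\Psi$ a power. Hence $\kappa\ge k^2$.

At a general point, the initial forms of a subspace of rank one and dimension $\rho$ are the first $\rho$ powers of a linear form. They belong to the system, so $\rho\le k-1$. Therefore
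\[
J_s(N)\lesssim N^{2s+\epsilon}+N^{4s-\kappa+\epsilon}.
\]
The diagonal solutions and the Cauchy--Schwarz inequality show that both terms are needed.

\section{Arbitrary sets on a surface}

In this section we prove Theorem \ref{main-2}. We take $r=2$ and $\Phi(x)=x$.

\subsection{Curves and projections}

\begin{lem}\label{curves}
Let $C\subset\C^n$ be an irreducible curve of degree at most $E$, and let $A\subset C\cap\Z^n\cap[-N,N]^n$ be non-empty. Then
\[
\Lambda_p(A)\lesssim_{n,E,p,\epsilon}N^\epsilon\big(1+|A|^{\frac12-\frac{\kappa(C)}p}\big).
\]
\end{lem}

\begin{proof}
We may assume that $|A|>E^2$. By B\'ezout's theorem, the polynomials of degree at most $E$ that vanish on $A$ then define $C$. By Cramer's rule, they have a basis with integer coefficients of size $N^{O(1)}$. Theorem \ref{main-1} gives $\Lambda_{2\kappa(C)}(A)\lesssim N^\epsilon$. Use H\"older's inequality for smaller $p$, and interpolate with the trivial $L^\infty$ bound for larger $p$.
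\end{proof}

It therefore suffices to prove that
\begin{equation}\label{goal}
\Lambda_p(A)\lesssim N^\epsilon\Lambda_0,
\end{equation}
where $\Lambda_0$ is the largest value of $\Lambda_p(A')$ over the sets $A'\subset A$ contained in a curve in $X$, possibly reducible, of degree $O_{X,p,\epsilon}(1)$. This is trivial unless the integer points of $X$ are Zariski dense. So we may assume that $X$ is defined over $\Q$.

Among the subspaces $W\supset V^\infty$ with $\rk_XW=1$, let $\rho$ be the largest value of $\dim W/V^\infty$. Suppose first that $\rho(\rho+1)>\kappa(X)$. Then the extremal $W$ is unique. Indeed, two distinct ones would span a space of rank two. At a general point they would give two independent initial forms in each degree from $1$ to $\rho$, and so $\kappa(X)\ge\rho(\rho+1)$.

It follows that $W$ is defined over $\Q$. It gives an integer linear map $\pi$ taking $X$ into a curve $C$ with $2\kappa(C)=\rho(\rho+1)>p$. We have
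\[
f(\alpha+\pi^{\mathsf T}\beta)=\sum_zf_{\pi^{-1}(z)}(\alpha)e^{2\pi i\,\beta\cdot z}.
\]
Apply Lemma \ref{curves} in $\beta$, and then Minkowski's inequality in $\alpha$. This gives
\[
\|f\|_p\lesssim N^\epsilon\Big(\sum_z\|f_{\pi^{-1}(z)}\|_p^2\Big)^{1/2}.
\]
The fibres of $\pi$ in $X$ lie in curves of bounded degree, so \eqref{goal} follows.

From now on assume that $\rho(\rho+1)\le\kappa(X)$. Since $p\le\kappa(X)$, the terms of \eqref{gamma} with $Y=X$ and $\rk_XW=0,1,2$ are all at most zero, and $W=V$ gives zero. Thus $\Gamma_X=0$.

\subsection{Curves modulo a prime}

Every unlimited prime is generic for $X$. Choose $\Delta$, the $\psi_m$ and $M$ for $Y=X$ to be standard. For a prime $q$ and an exceptional polynomial $P$, write $Z(P)=Z(P,1)$, and define
\[
\mathcal N_q(f)^p=\int_{\T^n}\max_P\frac1{|B_q|}\sum_{\beta\in B_q}|f_{Z(P)}(\alpha+\beta)|^p\,d\alpha .
\]
Consider the statement that, for every prime $q\ge T$ and every finite sum $f$ supported on $X\cap\Z^n$,
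\begin{equation}\label{surface-step}
\|f\|_p\le\frac1q\sum_{t=1}^Tq^{\epsilon t}\,\D_{q^t}(f)+\mathcal N_q(f).
\end{equation}
By Lemma \ref{dichotomy} with $\mu=1$ and $L=L'=2$, its internal version holds for every unlimited $T$. By underspill and transfer, it holds for a standard $T$. We fix this $T$, and work with ordinary primes from here on.

For large $q$, the reduction of $X$ modulo $q$ is a geometrically irreducible surface, on which neither $\Delta$ nor any test polynomial vanishes identically. Each exceptional $P$ therefore cuts out on it $O(1)$ irreducible curves over $\overline{\mathbb F}_q$, of degree $O(1)$. Call these the exceptional curves. Two distinct ones share $O(1)$ points.

\begin{lem}\label{narrow}
Let $A'\subset X\cap\Z^n$ be finite. Let $\Lambda^*$ be the largest value of $\Lambda_p(A'')$ over the sets $A''\subset A'$ contained in some $Z(P)$ or in one class modulo $q$. Then every $f$ supported on $A'$ satisfies $\mathcal N_q(f)\lesssim\Lambda^*\|a\|_2\log q$.
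\end{lem}

\begin{proof}
Normalise $\|a\|_2=1$, and let $\theta$ denote classes modulo $q$. The classes with $\|a1_\theta\|_2\le q^{-n}$ contribute at most $\Lambda^*$. Divide the others into $O(\log q)$ families, in each of which $\|a1_\theta\|_2$ varies by a factor of at most two. It suffices to treat one family. If it has $J$ members, then $\|a1_\theta\|_2\le2J^{-1/2}$ for each of them.

As long as some exceptional curve contains more than $J^{1/2}$ of the remaining classes, remove those classes and call them a block. We obtain at most $J^{1/2}$ disjoint blocks, lying on distinct curves. No exceptional curve contains more than $J^{1/2}$ of the classes left over.

A set $Z(P)$ contains the blocks whose curves are among its $O(1)$ components, and it meets every other block in $O(1)$ classes. Hence its intersection with our family consists of $O(1)$ whole blocks and a set $\Theta$ of $O(J^{1/2})$ further classes. The whole blocks contribute to $\mathcal N_q(f)$ at most a constant times
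\[
\Big(\sum_{\text{blocks }\mathcal B}\|f_{\mathcal B}\|_p^p\Big)^{1/p}\le\Lambda^*.
\]
On a coset of $B_q$, the functions $f_\theta$ are multiples of distinct characters. By the inequalities of Hausdorff--Young and H\"older, on this coset
\[
\Big\|\sum_{\theta\in\Theta}f_\theta\Big\|_p\le|\Theta|^{1-\frac2p}\Big(\sum_\theta\|f_\theta\|_p^p\Big)^{1/p},
\]
where the last sum may be extended to the whole family. After integration over the cosets, the further classes contribute at most a constant times $J^{\frac12-\frac1p}\cdot\Lambda^*J^{\frac1p-\frac12}=\Lambda^*$.
\end{proof}

\subsection{Completion of the proof}

Let $E_1\ge1$ bound the degrees of the exceptional polynomials. Let $\mathcal L$ be the lattice of restrictions to $X$ of the integer polynomials of degree at most $E_1$. For $A'\subset A$, let $\iota(A')$ be the index in $\operatorname{Hom}(\mathcal L,\Z)$ of the subgroup generated by the evaluations at the points of $A'$. If $\iota(A')=\infty$, then a non-zero element of $\mathcal L$ vanishes on $A'$, so $\Lambda_p(A')\le\Lambda_0$. Otherwise $\iota(A')$ divides a non-zero determinant of evaluations. Hence $\iota(A')\le N^{c}$, for a constant $c$.

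The degree $E_1$ depends on $\epsilon$, so some care is needed to make $c$ independent of $\epsilon$. Each block in the proof of Lemma \ref{narrow} lies on a single irreducible curve. It is therefore contained in the zero set modulo $q$ of $\Delta$ or of a single test polynomial. The proof of that lemma thus remains valid if $\Lambda^*$ is defined using only these zero sets and single classes. We use this form, and replace $E_1$ by a bound for the degrees of $\Delta$ and the $\psi_m$. Then $\mathcal L$ and $c$ depend only on $X$.

Let $\iota(A')$ be finite, and let $q_0$ be a large constant. By Chebyshev's estimate there is a prime $q\nmid\iota(A')$ with $q_0\le q\le c_1\log N$, where $c_1$ depends on $c$ and $q_0$. For $A''\subset A'$, the index $\iota(A'')$ is infinite or a multiple of $\iota(A')$. If it is finite and $A''$ lies in one class modulo $q^t$, it is also a multiple of $q^t$, since $\mathcal L$ has rank at least two. If it is finite and $\Delta$ or a test polynomial vanishes modulo $q$ on $A''$, it is a multiple of $q$, since that polynomial is not in $q\mathcal L$.

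Put $N_1=N^c(c_1\log N)^T$. We prove by downward induction on $\iota(A')$ that
\[
\Lambda_p(A')\le\Lambda_0\big(N_1/\iota(A')\big)^\epsilon
\]
whenever $\iota(A')$ is finite. By the previous paragraph and the inductive hypothesis, a piece of $A'$ in one class modulo $q^t$, $t\le T$, has constant at most $\Lambda_0(N_1/(q^t\iota(A')))^\epsilon$. This includes pieces of infinite index, since $q^t\iota(A')\le N_1$. The same bound with $t=1$ holds for $\Lambda^*$. So \eqref{surface-step} and Lemma \ref{narrow} give
\[
\Lambda_p(A')\le\Big(\frac Tq+O\big(q^{-\epsilon}\log q\big)\Big)\Lambda_0\Big(\frac{N_1}{\iota(A')}\Big)^\epsilon .
\]
The first factor is at most one if $q_0$ is large, which closes the induction. Hence $\Lambda_p(A)\lesssim N^{(c+1)\epsilon}\Lambda_0$. Since $c$ does not depend on $\epsilon$, this proves \eqref{goal} and Theorem \ref{main-2}. \qed

\begin{proof}[Proof of Corollary \ref{cubic}]
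The surface $X=\Phi(\C^2)$ has $\kappa(X)=9$. A curve $C\subset X$ with $2\kappa(C)<9$ lies in an affine plane. Its projection to the $(t,s)$-plane is a line. Otherwise $\Psi_t$ and $\Psi_s$ would both be affine functions of $t,s$ on it, and two conics with independent quadratic parts would share a component that is not a line.

If this line contains two integer points, then $\Psi$ does not vanish on its direction, because $\Psi$ is irreducible. Along the line, $\Psi$ then has degree three and its directional derivative has degree two. So $C$ spans three dimensions, a contradiction. Each such $C$ therefore contains at most one integer point, and Theorem \ref{main-2} gives the estimate.

Finally, take $a_x=1$. A neighbourhood of $\alpha=0$ of measure about $N^{-9}$ gives $\|f\|_p\gtrsim N^{1-9/p}\|a\|_2$. So the estimate fails for $p>9$.
\end{proof}

\end{document}
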